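# The Vafa–Witten formula in every rank, and S-duality for surfaces with a holomorphic two-form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a smooth projective surface with $H_1(S,\mathbb Z)=0$ and $p_g>0$. For every rank $r$ we compute the horizontal and vertical parts of the refined $SU(r)$ Vafa–Witten partition function in closed form. In particular we determine the virtual $\chi_y$-genera of the moduli spaces of stable sheaves on $S$. For prime $r$ we prove that the resulting partition function satisfies the S-duality transformation. The main tool is a formula for all descendent integrals in all ranks.

## 1. Introduction

Vafa and Witten [VW] predicted that generating series of Euler characteristics of instanton moduli spaces are modular. Zhao [Z] in rank one, and Jiang–Li–Zhao [JLZ] in all ranks, explained one factor of this prediction, the blow-up factor, as the character of a Fock space. When $p_g>0$ the blow-up factor splits into $2^{r-1}$ terms, which govern the partition function of every such surface. We compute these terms.

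Throughout, $S$ is a smooth complex projective surface with $H_1(S,\mathbb Z)=0$, $p_g>0$ and a polarization $H$. Write $K=K_S$ and $\chi=\chi(\mathcal O_S)$. The Seiberg–Witten invariants satisfy $SW(0)=1$ and $SW(K-\beta)=(-1)^\chi SW(\beta)$, and $\beta^2=\beta K$ whenever $SW(\beta)\ne0$.

The Gieseker moduli space $M=M(r,c_1,c_2)$ has virtual dimension $\mathrm{vd}=2rc_2-(r-1)c_1^2-(r^2-1)\chi$. Put $\widehat\chi(M)=y^{-\mathrm{vd}/2}\chi^{\rm vir}_{-y}(M)$.

The refined Vafa–Witten series [TT, Th] is $1/r$ times a sum of contributions of $\mathbb C^*$-fixed Higgs sheaves, normalized as in [AKL]. The *horizontal* contribution is the generating series of the $\widehat\chi(M)$. The *vertical* contribution comes from sums of $r$ eigensheaves of rank one. For prime $r$ nothing else contributes [Th].

### 1.1. Previous results

- Laarakker [La] expressed the vertical contribution through universal series. Arbesfeld–Kool–Laarakker [AKL] found relations that determine these series for $r=2$, but not for any $r\ge3$.
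- Closed formulas were conjectured for $r\le5$, and for $r\le4$ in the refined case [VW, GK1, GK2, GKL]. I know of no complete conjecture for $r\geq6$.
- On surfaces of general type the horizontal formula was conjectural even for $r=2$ [GK1]. Its expected shape in rank $r$ is [GKL, Conjectures 1.10 and 1.13]. Joyce has announced a structure theorem in terms of universal functions [Jo]; see also the survey [GKMT]. We do not use it.
- S-duality was proved for K3 surfaces in prime rank [JK].

### 1.2. The formulas

Fix $r\ge2$. Put
$$\zeta=e^{2\pi i/r},\qquad q=e^{2\pi i\tau},\qquad y=e^{2\pi iz}=e^m,\qquad [x]=e^{x/2}-e^{-x/2}.$$
Let $\vartheta_1,\vartheta_2,\vartheta_4$ be the Jacobi theta functions, with $\vartheta_4(u|\tau)=\sum(-1)^nq^{n^2/2}e^{2\pi inu}$, and let $\eta$ be Dedekind's function. Set
$$\psi(\tau,z)=q^{1/2}[m]\prod_{n\ge1}(1-q^n)^{10}(1-yq^n)(1-y^{-1}q^n),$$
$$\Theta_\ell=\sum_{v\in A_{r-1}+\omega_\ell}q^{(v,v)/2}y^{(v,\rho)},\qquad \Theta^\vee=\sum_{\ell\in\mathbb Z/r}\Theta_\ell .$$
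Here $\omega_0=0$, the other $\omega_\ell$ are the fundamental weights, and $\rho$ is their sum.

Call $(v_1,\dots,v_{r-1})\in\mathbb C^{r-1}$ *admissible* if $v_{r-j}=-v_j$ and
$$X(v_j+j\tau)=y^{-j}X(v_j),\qquad\text{where } X(v)=\frac{\vartheta_2(v+rz/2\,|\,r\tau)}{\vartheta_2(v-rz/2\,|\,r\tau)}. \tag{1.1}$$
For $I\subset\{1,\dots,r-1\}$ put $N=N(I)=\sum_{j\in I}j$. Let $v_j^I=v_j+j\tau$ if $j\in I$, and $v_j^I=v_j$ otherwise. Define
$$d_I=(-1)^{|I|+N}q^{-\frac{N^2}{2r}}y^{\frac{(r-1)N}2}\frac{\prod_{j<k}\vartheta_1(v_j^I-v_k^I\,|\,r\tau)}{\prod_j\vartheta_2(v_j^I-rz/2\,|\,r\tau)^{r-1}},\qquad e_I=\frac{d_I}{\sum_{r\mid N(I')}d_{I'}}. \tag{1.2}$$
There are unique $C_0$ and $C_{jk}$ $(j\le k)$ with $e_I^{-1}=C_0\prod_{j\le k\text{ in }I}C_{jk}$. For $\mu\in H^2(S,\mathbb Z/r)$ put
$$\Phi_\mu(\tau,z)=C_0^{K^2}\sum_{\sum j\beta_j\equiv\mu}\ \prod_{j=1}^{r-1}SW(\beta_j)\prod_{j\le k}C_{jk}^{\beta_j\beta_k}.$$
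By Lemma 2.1, this is a single-valued meromorphic function, independent of the admissible tuple. Finally put
$$Z^{\rm ver}_\mu=\Big(\frac{(-1)^{r-1}}{\psi(r\tau,rz)}\Big)^{\chi}\Big(\frac{\eta^r}{\Theta_0}\Big)^{K^2}\Phi_\mu(\tau,z),$$
$$Z^{\rm hor}_\mu=\frac{r^{2+K^2-\chi}}{\psi(\tau/r,z)^{\chi}}\Big(\frac{\eta^r}{\Theta^\vee}\Big)^{K^2}\sum_{\mu'}\zeta^{\mu\mu'}\,\Phi_{\mu'}\Big(-\frac1\tau,\frac z\tau\Big).$$

**Theorem A.** *For every $r\geq 2$, if there are no strictly semistable sheaves, $\widehat\chi(M(r,c_1,c_2))$ is the coefficient of $q^{c_2-\frac{r-1}{2r}c_1^2-\frac{r\chi}2+\frac{rK^2}{24}}$ in $[m]^\chi Z^{\rm hor}_{c_1}$.*

**Theorem B.** *For every $r\geq 2$, the vertical contribution is $[m]^\chi Z^{\rm ver}_{c_1}$.*

Let $\mathrm{pr}_\mu$ keep the terms whose $q$-exponent lies in $-\frac{r-1}{2r}\mu^2-\frac{r\chi}2+\frac{rK^2}{24}+\mathbb Z$. Put $Z_\mu=\frac1r(Z_\mu^{\rm ver}+\mathrm{pr}_\mu Z_\mu^{\rm hor})$.

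**Theorem C (S-duality).** *Let $r$ be prime and $\mathsf m=r\chi+\frac{r(r^2-1)}{12}K^2$. Then*
$$Z_\mu\Big(-\frac1\tau,\frac z\tau\Big)=(-1)^{r\chi}\,\tau^{-5\chi}\Big(\frac\tau i\Big)^{K^2/2}e^{-\pi i\mathsf mz^2/\tau}\,r^{-b_2(S)/2}\sum_{\mu'}\zeta^{-\mu\mu'}Z_{\mu'}(\tau,z).$$

For prime $r$, Theorems A and B identify $[m]^\chi Z_{c_1}$ with the Vafa–Witten series whenever $c_1$ is algebraic and there are no strictly semistable objects. For the other classes $\mu$, Theorem C uses the same formulas as the definition of $Z_\mu$. We do not compare these with the Joyce–Song or twisted-sheaf definitions.

At $y=1$, Theorem C gives the transformation in [GKL, Conjecture 1.9]. Theorems A and B prove [GKL, Conjectures 1.10 and 1.13] for our surfaces, with $C_{jk}(-1/\tau)$ understood by analytic continuation along any path. For $r=2$, Theorem A is the Göttsche–Kool conjecture [GK1].

For $\operatorname{Im}\tau\gg0$ there is a *distinguished* admissible tuple, with $W_j=e^{2\pi iv_j}=[jm]/[(r-j)m]+O(q)$. Put $\theta(x)=\prod_{n\ge0}(1-q^{rn}x)(1-q^{rn+r}/x)$. For this tuple, (1.2) reads
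$$\begin{aligned}C_{jk}&=q^{-\frac{j(r-k)}r}\,\frac{\theta(q^jW_j/W_k)\,\theta(q^kW_k/W_j)}{\theta(W_j/W_k)\,\theta(q^{k-j}W_k/W_j)}\qquad(j<k),\\
C_{jj}^{-1}&=(-1)^{j-1}q^{\frac{j(r-j)}{2r}}\Big(\frac{y^{j/2}\,\theta(-y^{-r/2}W_j)}{\theta(-y^{-r/2}q^jW_j)}\Big)^{r-1}\prod_{k\ne j}\frac{\theta(q^jW_j/W_k)}{\theta(W_j/W_k)}.\end{aligned}\tag{1.3}$$
For example, $r=3$ and $y=1$ give $W_1=\frac12+\frac98q-\frac{27}{16}q^2+\cdots$ and $C_{12}=\frac43q^{-1/3}(1+5q-7q^2+\cdots)$. This agrees to the order shown with the conjectured value $4\Theta_0/\Theta_1$. We have not reduced (1.3) to the particular expressions proposed in [GK2, GKL] for $r=3,4,5$.

**Sources of the method.** Moving Mochizuki's residue along a curve is the idea of Göttsche–Nakajima–Yoshioka [GNY], who treated rank two Donaldson invariants. The loop equations and spectral curves come from [MN, NO, NP, Ne], and the nodal curves are the massive vacua of [DW]. The reduction to rational curves follows [OP].

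## 2. Preliminaries

We take $y$ generic in analytic arguments. The sign $\propto$ means equality up to a factor independent of $I$.

### 2.1. Admissible tuples

Put $v_j=-ru_j/\tau$ and apply Jacobi's imaginary transformation. Admissible tuples at $(-1/\tau,z/\tau)$ correspond to tuples with $u_{r-j}=-u_j$ and
$$X^h(u_j+j/r)=X^h(u_j),\qquad X^h(u)=\frac{\vartheta_4(u+z/2\,|\,\tau/r)}{\vartheta_4(u-z/2\,|\,\tau/r)}. \tag{2.1}$$
Let $u_j^I=u_j+j/r$ for $j\in I$, and $u_j^I=u_j$ otherwise. The Gaussian factors combine by the identity
$$\sum_{j<k}(u_j-u_k)^2-(r-1)\sum_j(u_j+z/2)^2=-\Big(\sum u_j\Big)^2-(r-1)z\sum u_j+\text{const}. \tag{2.2}$$
Since $\sum u_j^I=N/r$, we obtain
$$d_I\Big(-\frac1\tau,\frac z\tau\Big)\ \propto\ d_I^h:=(-1)^{|I|}e^{\pi ir\sum u_j^I}\,\frac{\prod_{j<k}\vartheta_1(u_j^I-u_k^I\,|\,\tau/r)}{\prod_j\vartheta_4(u_j^I+z/2\,|\,\tau/r)^{r-1}}. \tag{2.3}$$

**Lemma 2.1.** *The functions $\Phi_\mu$ and $\sum_{N(I)\equiv\ell}e_I$ do not depend on the admissible tuple.*

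*Proof.* The function $X^h(u+j/r)/X^h(u)$ is elliptic of degree two and invariant under $u\mapsto-u-j/r$. So any two tuples are related by lattice translations and by these reflections, applied to $u_j$ for $j<r/2$ while keeping $u_{r-j}=-u_j$.

The expression (2.3) is antisymmetric and $1$-periodic in the $u_j^I$. Adding $\tau/r$ to one variable multiplies it by a constant times $e^{2\pi i\sum u_k^I}$. Opposite translations of $u_j$ and $u_{r-j}$ therefore preserve every $e_I$.

The reflection permutes the $e_I$. It exchanges the cases $I\cap\{j,r-j\}=\emptyset$ and $I\supset\{j,r-j\}$, and fixes the other two. This preserves $N(I)$ modulo $r$. In $\Phi_\mu$ it is undone by $(\beta_j,\beta_{r-j})\mapsto(K-\beta_{r-j},K-\beta_j)$. Indeed, a quadratic form in $(K,\beta)$ is determined, modulo the relations $\beta_j^2=\beta_jK$, by its values at the points $(1,\mathbf 1_I)$. ∎

### 2.2. Results we use

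For $f=\sum f_kx^k$ write $\operatorname{Tr}f(\mathbb E)=\sum k!\,f_k\operatorname{ch}_k(\mathbb E)$. Universal sheaves are normalized, rationally, so that $c_1(\mathbb E)$ is pulled back from $S$. For families, $\chi(\cdot,\cdot)$ denotes $R\mathrm{Hom}$ along $S$.

We write $\int_M$ for the virtual integral. If there are strictly semistable sheaves we use Mochizuki's extension [Mo, §7.3], normalized so that a reduced stable point counts $1$.

**(M) Mochizuki's recursion.** Let $E$ have rank $r\geq 2$ and Chern classes $c_1,c_2$. Let $L$ be a line bundle such that $E\otimes L^{-1}$ has slope greater than $KH$. Put $\mathbb I=I_{\mathcal Z}(\beta)\otimes Le^a$ on $S^{[n]}\times S$, where $a$ is an equivariant parameter. Let $M^\flat$ be the rank $r-1$ moduli space with the complementary Chern character, and let $\mathbb E^\flat$ be its universal sheaf tensored with $e^{-a/(r-1)}$. For a polynomial $\mathsf P$ in descendents set
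$$\mathcal G=\frac{(-a)^{\chi(L,E)}}{r-1}\sum_{\beta,n}SW(\beta)\int_{S^{[n]}\times M^\flat}e(\mathcal O(\beta)^{[n]})\,\mathsf P(\mathbb I+\mathbb E^\flat)\,\frac{e(\chi(\mathbb I,\mathbb E^\flat))\,e(\chi(\mathbb E^\flat,\mathbb I))}{e(\chi(Le^a,\mathbb E^\flat))}.$$
For $0\le j<\chi(L,E)$, the coefficient of $a^j$ in $\mathcal G$ is $-\frac{\delta_{j0}}r\int_M\mathsf P(\mathbb E)$.

This is the transition formula for $L$-Bradlow pairs [Mo, §7.5], with insertion $\mathsf P\,\omega^{\chi(L,E)-1-j}$. For $j=0$ it is the inductive step of [Mo, Theorem 7.5.2]. For small stability parameter, the pair integral is given by the projective bundle formula, so it vanishes for $j>0$. With strictly semistable sheaves this last fact follows from the two-section transition formula [Mo, §7.2], which has no wall terms when $p_g>0$.

**(U) Universality** [EGL]. Suppose a series of tautological integrals over the $S^{[n]}$ is multiplicative under disjoint unions of surfaces. Then its logarithm is $\int_SF$, where $F$ is a universal series in $K$, $c_2(S)$ and the input classes. The series $F$ is $\epsilon_1\epsilon_2$ times the logarithm of the equivariant series of $\mathbb C^2$, which is regular at $\epsilon=0$ [NY]. Here $K=\epsilon_1+\epsilon_2$ and $c_2(S)=\epsilon_1\epsilon_2$.

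**(E) Elliptic surfaces.** Let $S$ be a minimal elliptic surface with a section and fibre $\mathsf F$. Let $c_1\mathsf F=1$ and let $H$ be suitable. If $\mathrm{vd}=0$, then $M$ is a reduced point [Br]. If $S$ is K3, then $M$ is deformation equivalent to $S^{[\mathrm{vd}/2]}$ [Yo], and $\sum_n\widehat\chi(S^{[n]})q^{n-1}=[m]^2/\psi^2$ [GS].

**(B) Blow-ups** [KLT]. Blow up a point, with exceptional curve $\mathsf E$, and replace $c_1$ by $c_1+\ell\mathsf E$. In the absence of strictly semistable sheaves, this multiplies $\sum_{c_2}\widehat\chi(M)q^{c_2-\frac{r-1}{2r}c_1^2}$ by $q^{r/24}\Theta_\ell/\eta^r$. We use this only for K3 surfaces.

### 2.3. Nonlinear insertions

**Lemma 2.2.** *Suppose $\langle\exp(-\int_S\operatorname{Tr}f(\mathbb E))\rangle=\exp\int_SF(f)$, where $F$ is a series in the $f_k\in H^*(S)$, evaluated by cup product. Insert $\exp\int_SU(P)$, where $U$ is a series in the $P_k=\operatorname{Tr}x^k(\mathbb E)$. Provided the sums converge formally, the result is $\exp\int_SF^U$ for a universal $F^U$. Modulo $c_2(S)$, the series $F^U$ is the critical value of*
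$$(g,P)\longmapsto F(f+g)+\sum g_kP_k+U(P).$$

*Proof.* The insertion is a differential operator in $f$. By Wick's theorem, the logarithm of the result is a sum over connected bipartite graphs. Their vertices are derivatives of $F$ and $U$, and each edge carries minus the diagonal class. The diagonal has self-intersection $c_2(S)$, so a graph with $l$ loops contributes a single integral over $S$ with a factor $c_2(S)^l$. The sum over trees is the critical value. ∎

The same proof applies to several sheaves, and equivariantly on $\mathbb C^2$.

## 3. All descendent integrals

Write $f=f^{(0)}+f^{(2)}+f^{(4)}$ according to degree in $H^*(S)$, and put
$$t=\partial^2f^{(0)},\qquad s=\partial f^{(2)},\qquad \partial=d/dx.$$
All coefficients of $f$ are formal variables, except that $t(0)=\log q$. Define
$$Z_r(f)=\sum_{c_2}\int_{M(r,c_1,c_2)}\exp\Big(-\int_S\operatorname{Tr}f(\mathbb E)\Big).$$
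Half-integral powers of $q$ enter only through an overall factor $q^{-c_1K/2}$, which we ignore when naming coefficient rings.

### 3.1. Statement

Introduce a coordinate $w$ by
$$x=c+w+\bar w,\qquad\bar w=-\lambda/w.$$
In §§3–5 a bar denotes this involution. Decompose functions of $x$ as $\varphi(x)=\varphi_0+\varphi_+(w)+\varphi_+(\bar w)$, where $\varphi_+$ contains only positive powers.

Let $\operatorname{Res}$ be the coefficient of $dw/w$ in the expansion at $w=\infty$. The pairing $\langle\varphi,\varphi'\rangle=\operatorname{Res}\varphi(w)\,d\varphi'(\bar w)$ on series in positive powers of $w$ is symmetric. We have
$$\langle\varphi,\log(1-w/p)\rangle=\varphi(\bar p),\qquad x(p)-x(w)=p\,(1-w/p)(1-\bar w/p). \tag{3.1}$$

Choose $\lambda_*$ with $\lambda_*^r=q$, and let $\mathsf R=\mathbb C[\lambda_*^{\pm1}][[\partial t(0),\partial^2t(0),\dots]]$. Let $t_1$ be the coefficient of $w$ in $t_+$. Determine $\lambda,c\in\mathsf R$, reducing to $\lambda_*,0$, and define $Y$ and $R$, by
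$$\lambda^r=e^{t_0},\qquad rc+\lambda t_1=0,\qquad Y=w^re^{t_+(\bar w)},\qquad R=Y/\bar Y. \tag{3.2}$$
Then $Y\bar Y=(-1)^re^t$ and $Y=x^r(1+O(x^{-2}))$. Weierstrass preparation in $x$ gives a factorization
$$e^{-t/2}(Y-\bar Y)=(-1)^{r-1}\gamma\,(w-\bar w)\,Q(w)Q(\bar w),\qquad Q(w)=e^{\sigma(w)}\prod_{j=1}^{r-1}(1-w/p_j), \tag{3.3}$$
where $\gamma$ is independent of $w$ and $\sigma(0)=0$. We call the pairs $\{p_j,\bar p_j\}$ *nodes*. The factorization is unique once a point $p_j$ is chosen in each node. The *standard choice* has $p_j=i\Lambda e^{-\pi ij/r}$ for constant $t$, where $\Lambda=q^{1/2r}$ and $\lambda_*=\Lambda^2$.

Put $Q_j(w)=Q(w)/(1-w/p_j)$ and
$$J=\log Q+\tfrac12\log(1+w^2/\lambda),\qquad\mathfrak a=\prod_j(p_j-\bar p_j),\qquad\mathfrak b=\prod_je^{-\sigma(p_j)}\prod_{j\le k}\Big(1-\frac{\bar p_j}{p_k}\Big),$$
$$\mathfrak v_j=-\frac{p_jQ_j(p_j)}{\bar p_jQ_j(\bar p_j)},\qquad\mathfrak x_{jk}=\frac{(p_j-\bar p_k)(\bar p_j-p_k)}{(p_j-p_k)(\bar p_j-\bar p_k)}.$$
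Define
$$\begin{aligned}\mathcal C={}&\mathfrak a^\chi\mathfrak b^{K^2}\lambda^{-c_1(c_1-K)/2}\gamma^{c_1K}\sum_{\beta_1,\dots,\beta_{r-1}}\prod_jSW(\beta_j)\Big(\frac{\bar p_j}{p_j}\Big)^{c_1\beta_j}\mathfrak v_j^{\beta_j^2}\prod_{j<k}\mathfrak x_{jk}^{\beta_j\beta_k}\\&\times\exp\int_S\Big(-\operatorname{Res}f^{(4)}d\log Y+\tfrac12\langle s_+,s_+\rangle-c_1s_0-K\langle s_+,J\rangle+\sum_j\beta_j\big(s_+(\bar p_j)-s_+(p_j)\big)\Big).\end{aligned}\tag{3.4}$$

**Theorem 3.1.** *For each $r\ge1$ there are units $A_0,B_0\in\mathsf R$ such that, for all $S$, $H$ and $c_1$,*
$$Z_r(f)=r\sum_{\lambda_*^r=q}A_0^\chi B_0^{K^2}\,\mathcal C .$$
*They are homogeneous for the grading $\deg\lambda_*=2$, $\deg\partial^kt(0)=-k$.*

The sum $\mathcal C$ is symmetric in the nodes. It is also independent of the choice of the $p_j$. Indeed, the flip $p_j\leftrightarrow\bar p_j$ acts by
$$\gamma\mapsto\gamma\frac{\bar p_j}{p_j},\quad\mathfrak a\mapsto-\mathfrak a,\quad\mathfrak b\mapsto\mathfrak b\mathfrak v_j,\quad\mathfrak v_j\mapsto\mathfrak v_j^{-1},\quad\mathfrak v_k\mapsto\mathfrak v_k\mathfrak x_{jk},\quad\mathfrak x_{jk}\mapsto\mathfrak x_{jk}^{-1}, \tag{3.5}$$
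and it adds $s_+(p_j)-s_+(\bar p_j)$ to $\langle s_+,J\rangle$. The substitution $\beta_j\mapsto K-\beta_j$ undoes these changes.

**Lemma 3.2.** *For $c_1=0$, each summand of $\mathcal C$ is $\prod SW(\beta_j)$ times an expression $\exp\int_SF(f)$ as in Lemma 2.2. With the standard choice, the summand for general $c_1$ is obtained by substituting $f(x+c_1/r)$ for $f(x)$ and multiplying by $q^{-c_1^2/2r}\prod\zeta^{jc_1\beta_j}$, where the term $\frac12x^2\log q$ is left unshifted.*

*Proof.* Vary $f^{(0)}$ by $\delta f$, and write $s=\partial\delta f$. At fixed $x$, the differential $(\delta\log Y)dx$ is coefficientwise a Laurent polynomial in $w$, and it is $O(w^{-2})dw$. Its sum with its conjugate is $ds$. Hence
$$(\delta\log Y)\,dx=d\,s_+(\bar w). \tag{3.6}$$
So the one-form $-\operatorname{Res}\delta f\,d\log Y$ has the symmetric derivative $\langle s_+,s_+\rangle$.

By (3.6), $s_+(\bar p_j)-s_+(p_j)$ is the variation of $-\frac12\int_{\bar p_j}^{p_j}x\,d\log R$. Next, (3.3) gives
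$$1-R^{-1}=\frac{\gamma e^{t_0/2}}{\prod p_j}\,e^{\frac12(t_+(w)-t_+(\bar w))+\sigma(w)+\sigma(\bar w)}\Big(1-\frac{\bar w}w\Big)\prod_j\Big(1-\frac{\bar w}{p_j}\Big)\Big(1-\frac{\bar w}{\bar p_j}\Big).$$
Therefore
$$\operatorname{Res}\log(1-R^{-1})\,d\big(s_+(\bar w)-s_+(w)\big)=2\langle s_+,J\rangle+\sum_j\big(s_+(p_j)-s_+(\bar p_j)\big). \tag{3.7}$$
The left side is the variation of $\operatorname{Res}\mathrm{Li}_2(R^{-1})\,dx$. Thus all the one-forms in (3.4) are exact, which proves the first claim.

Now put $s=t$ in (3.7). Since $\log(1-R^{-1})\,d\log R$ is exact, the left side is $-2r\log(\gamma e^{t_0/2}/\prod p_j)$. Together with $R(p_j)=1$ this gives
$$\bar p_j/p_j=\zeta^je^{(t_+(\bar p_j)-t_+(p_j))/r},\qquad\gamma\lambda^{1/2}=e^{-\langle t_+,J\rangle/r}.$$
Translation of the whole of $f$ sends $s$ to $s+c_1t/r$, and $f^{(4)}$ to $f^{(4)}+c_1s/r+c_1^2t/2r^2$. Its effect on $\frac12x^2\log q$ is the factor $q^{-c_1^2/2r}$. The second claim follows from the last display and $\operatorname{Res}s\,d\log Y=rs_0+\langle s_+,t_+\rangle$. ∎

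### 3.2. Rank one

By Lemma 3.2 we may take $c_1=0$. By (U),
$$\log Z_1=\int_S\big(F_0+KF_1+K^2F_2+c_2(S)F_3\big).$$
Take $A_0=e^{12F_3}$ and $B_0=e^{F_2-F_3}$. It remains to identify $dF_0$ and $dF_1$.

On $\mathbb C^2$ put $\kappa=\epsilon_1+\epsilon_2$ and $\mathbf Y(x)=\exp\operatorname{Tr}\log(x-\mathbb E)$. The loop equation [Ne] says that the expectation of
$$\mathbf Y(x+\kappa/2)-e^{\tilde t(x)}\,\mathbf Y(x-\kappa/2)^{-1}$$
has no negative powers of $x$. Here $\tilde t=t+O(\epsilon^2)$ is the centred second difference quotient of $f$. The poles cancel between partitions that differ by one box.

By regularity in (U), expectations factorize modulo $\epsilon_1\epsilon_2$. Write $\langle\log\mathbf Y\rangle=\log Y_0+\kappa Y_1+\cdots$ and $\tilde Y_0=-e^t/Y_0$. Then
$$Y_0+\tilde Y_0\qquad\text{and}\qquad(Y_0-\tilde Y_0)Y_1+\tfrac12(Y_0+\tilde Y_0)\,\partial\log Y_0$$
have no negative powers. Together with $Y_0=x+O(x^{-1})$ and $Y_1=O(x^{-2})$, these conditions determine $Y_0$ and $Y_1$ recursively in $q$.

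They are solved by $Y_0=Y$ and $Y_1\,dx=-dJ(\bar w)$. Indeed, (3.3) gives
$$dJ(w)+dJ(\bar w)=d\log(R^{1/2}-R^{-1/2}). \tag{3.8}$$
So both expressions are invariant under the involution. They have at most simple poles at $w=\bar w$, hence none, and so they are series in $x$. Thus $dF_0=-\operatorname{Res}\delta f\,d\log Y$ and $dF_1=-\langle s_+,J\rangle$. With (3.6), this proves Theorem 3.1 for $r=1$.

## 4. The inductive step

Assume Theorem 3.1 in rank $r-1$, and mark its ingredients with $\flat$. Let $\mathcal G$ be the series in (M) for $\mathsf P=\exp(-\int_S\operatorname{Tr}f)$, summed over $c_2$. Put $\xi=c_1(L)$.

### 4.1. A curve joining ranks $r-1$ and $r$

Consider the equations
$$a=c+\nu+\bar\nu,\qquad-a\nu\lambda^{r-1}=e^{t_0},\qquad rc+\nu+\lambda t_1=0, \tag{4.1}$$
and put
$$Y=w^{r-1}(w-\nu)\,e^{t_+(\bar w)},\qquad g=-a\nu/\lambda.$$
For constant $t$, they define the curve
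$$\lambda^{r-1}\Big(\lambda-\frac{r-1}r\nu^2\Big)=q$$
over $\Bbbk=\mathbb C(q)$. On it, $a=\frac{r-1}r\nu-\lambda/\nu$ and $g=q/\lambda^r$. Its function field is $\mathbb K=\Bbbk(a,g)$. The poles of $a$ are:

- the locus $\mathsf h=\{\lambda=0\}$, which is also the polar locus of $g$;
- the closed point $\mathsf c=\{\nu=0\}=\{g=1\}$, with residue field $\mathbb C(\lambda_*)$ and uniformizer $1/a$.

At every zero of $a$ we have $\lambda=\infty$, so $g$ vanishes there.

For general $t$, solve (4.1) in $\mathbb K[[t]]$, keeping $a$ fixed. The solution is regular at $\mathsf c$, where it specializes to (3.2). Define the ingredients of (3.4) from the new $Y$, using (3.3). Let $\mathcal C_\xi$ be the sum (3.4) with each summand multiplied by
$$g^{-\xi c_1}\big(g^re^{-t_+(\nu)}\big)^{\xi(\xi+K)/2}\,Q(\nu)^{\xi K}\,e^{-\xi\cdot s_+(\nu)}\prod_j\Big(\frac{1-\nu/\bar p_j}{1-\nu/p_j}\Big)^{\xi\beta_j}. \tag{4.2}$$
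This sum is again invariant under permutations and flips, so $\mathcal C_\xi\in\mathbb K[[f]]$. It is regular at $\mathsf c$, and its value there is the $\mathcal C$ of §3.

Let $\mathbb K_{\mathsf h}$ be the completion of $\mathbb K$ along $\mathsf h$. It has degree $r-1$ over $\Bbbk((1/a))$.

**Proposition 4.1.** *There are homogeneous units $\mathcal A,\mathcal B\in\mathbb K_{\mathsf h}[[t]]$, independent of $S$, $c_1$ and $L$, such that $\mathcal G$ is the trace of $\mathcal A^\chi\mathcal B^{K^2}\mathcal C_\xi$ to $\Bbbk((1/a))[[f]]$.*

*Proof.* **The term $\beta=0$.** Only $n=0$ contributes, since $\mathcal O^{[n]}$ has a nowhere vanishing section for $n>0$. The Euler classes reduce to $e(\chi(\mathbb E^\flat,Le^a))$.

Absorb $(-a)^{\operatorname{ch}_2(E)}$ into $t$. By Riemann–Roch, the integral over $M^\flat$ is then $Z_{r-1}$, with $c_1^\flat=c_1-\xi$ and
$$\begin{gathered}t^\flat=t-\log(-a)-\log(a-x),\qquad s^\flat=s+(\xi-K/2)\log(a-x),\\f^{\flat(4)}=f^{(4)}-\big(\tfrac12\xi(\xi-K)+\chi[\mathrm{pt}]\big)\log(a-x).\end{gathered}$$
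The remaining factor is
$$(-a)^{-c_1\xi+\frac{r+1}2\xi^2-\frac12(c_1-r\xi)K+r\chi}\exp\int_S\Big(-f^{(4)}(a)-\xi s(a)-\tfrac12\xi^2t(a)\Big).$$

Here $x$ is centred at $-a/(r-1)$, so the equation for $c$ becomes $(r-1)c+\lambda t_1^\flat=-a$. By homogeneity, the substitution converges in $1/a$, coefficientwise in $f$.

Let $\nu$ be the large solution of $x(\nu)=a$. By (3.1), the rank $r-1$ equations become exactly (4.1). The sum over the $r-1$ values of $\lambda$ is the trace from $\mathbb K_{\mathsf h}$. Also $Y=(x-a)Y^\flat$.

The nodes of $Y$ are the $r-2$ nodes of $Y^\flat$ and one more, in which we choose the point $p=p_{r-1}$ near $\nu$. Uniqueness in (3.3) gives
$$Q^\flat=Q\cdot(1-w/\nu)^{-1/2},\qquad\gamma^\flat=(-a/\nu)^{1/2}\gamma,\qquad J^\flat(\bar\nu)=\log Q(\bar\nu).$$

Substitute in (3.4) and use (3.1). The terms involving $s$ and $f^{(4)}$ become those of (3.4) for $Y$, together with $\xi(s_+(\bar\nu)+s_0-s(a))=-\xi s_+(\nu)$. The factors with exponents $c_1(c_1-K)/2$, $c_1\beta_j$ and $\beta_j\beta_k$ are unchanged. The other exponents, apart from $\chi$ and $K^2$, carry the following factors:
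$$\begin{aligned}
c_1K:&\quad\gamma^\flat\nu^{1/2}(-a)^{-1/2}=\gamma,\\
\beta_j^2:&\quad\mathfrak v_j^\flat\Big(\frac{1-p_j/\nu}{1-\bar p_j/\nu}\Big)^{1/2}=\mathfrak v_j,\\
\xi c_1:&\quad\lambda/(-a\nu)=g^{-1},\\
\xi\beta_j:&\quad\frac{p_j}{\bar p_j}\,\frac{1-\bar p_j/\nu}{1-p_j/\nu}=\frac{1-\nu/\bar p_j}{1-\nu/p_j},\\
\xi^2/2:&\quad\lambda^{-1}\nu^2(1-\bar\nu/\nu)Y^\flat(\nu)(-a)^{r+1}e^{-t(a)}=g^re^{-t_+(\nu)},\\
\xi K:&\quad\frac{(-a)^{r/2}}{\gamma^\flat Q(\bar\nu)\big(\lambda\nu(1-\bar\nu/\nu)Y^\flat(\nu)\big)^{1/2}}=\big(g^re^{-t_+(\nu)}\big)^{1/2}Q(\nu).
\end{aligned}$$
All square roots are defined by the logarithms already chosen. The last two lines use $(1-\bar\nu/\nu)Y^\flat(\nu)=\nu^{r-1}e^{t_+(\bar\nu)}$. The last line also uses (3.3) at $w=\nu$, which reads
$$\gamma\,Q(\nu)Q(\bar\nu)=(\lambda/\nu)^{r-1}e^{t_+(\nu)-t(a)/2}.$$

The factors with exponents $\chi$ and $K^2$ define $\mathcal A$ and $\mathcal B$:
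$$\mathcal A\,\mathfrak a=A_0^\flat\mathfrak a^\flat\,Y^\flat(\nu)(-a)^r,\qquad\mathcal B\,\mathfrak b=B_0^\flat\mathfrak b^\flat(1-\bar\nu/\nu)^{1/8}Q(\bar\nu)^{1/2}.$$
By (3.5) and the line $\beta_j^2$, both $\mathcal A$ and $\mathcal B$ are invariant under flips of the old nodes. So they lie in $\mathbb K_{\mathsf h}[[t]]$.

**General $\beta=\beta_{r-1}$.** Put $\mathbb D=\mathbb I-Le^a$. By Serre duality, the additional Euler classes are
$$(-1)^{\chi(\mathbb D,\mathbb E^\flat)}e\big(\chi(\mathbb E^\flat,\mathbb D+\mathbb D\otimes K)\big),\qquad\operatorname{rk}\chi(\mathbb D,\mathbb E^\flat)=r(\xi\beta+\beta^2)-\beta c_1-(r-1)n.$$
Take out the sign $(-1)^{r(\xi\beta+\beta^2)+\beta c_1}$, and integrate over $M^\flat$ using the induction hypothesis.

By Lemma 3.2, (U) applies to the remaining sum over $n$. Its terms not involving $\beta$ were found above. The other terms can be computed by taking $\beta$ to be the class of a smooth rational curve in an arbitrary surface, with arbitrary self-intersection and arbitrary degrees of the other input classes.

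For such a curve $\iota:\mathbb P^1\to S$, the class $e(\mathcal O(\beta)^{[n]})$ is represented by $(\mathbb P^1)^{[n]}=\mathbb P^n$. Let $h$ be the hyperplane class and $x_h=a-h$. Then
$$\operatorname{Tr}\varphi(\mathbb D)=\iota_*\,\partial\varphi\big(x_h+\xi+\beta/2-n[\mathrm{pt}]\big).$$
Compared with $\beta=0$, we therefore replace $c_1^\flat$ by $c_1^\flat-\beta$, replace $s^\flat$ by $s^\flat+2\beta\log(x_h-x)$, and multiply by
$$e^{-\beta\cdot s(x_h)}\big((-1)^{r-1}G(x_h)\big)^{-\beta\xi-\beta^2/2}G(x_h)^n,\qquad G=\frac{(-1)^{r-1}e^t}{-a\,(Y^\flat)^2}=\frac{a-x}R.$$

We take the coefficient of $h^n$ and sum over $n$. By Lagrange inversion, this replaces $x_h$ by the solution $x_*$ of $a-x_*=G(x_*)$ and divides by $1+\partial G(x_*)$. Thus $R(x_*)=1$ and $x_*=x(p)$. By adjunction, the universal form of the last factor is $(1+\partial G(x_*))^{\beta(\beta+K)/2}$.

Now impose $\beta^2=\beta K$, restore the sign, and use (3.1). The coefficient of $\beta$ in the exponential is $2s_+(\bar p)+s_0-s(x_*)=s_+(\bar p)-s_+(p)$. The other new factors are:
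$$\begin{aligned}
\beta c_1:&\quad-\lambda/p^2=\bar p/p,\\
\beta\beta_j:&\quad\frac{p_j}{\bar p_j}\Big(\frac{p-\bar p_j}{p-p_j}\Big)^2=\mathfrak x_{j,r-1},\\
\beta\xi:&\quad-\frac{p^2\nu(1-\bar p/\nu)^2}{\lambda(a-x_*)}=\frac{1-\nu/\bar p}{1-\nu/p},\\
\beta^2:&\quad\frac{(-1)^rp^2(1-\bar p/p)}{\lambda\gamma\,Q(\bar p)^2}\;e^{-t(x_*)/2}\,Y^\flat(p)\big(1+\partial G(x_*)\big)=\mathfrak v_{r-1}.
\end{aligned}$$
For the last line, $Y^\flat(1+\partial G)=\partial(Y-\bar Y)$ at $p$, and (3.3) gives
$$e^{-t/2}\,\partial(Y-\bar Y)\big|_p=(-1)^r\gamma\,(1-\bar p/p)\,Q_{r-1}(p)Q_{r-1}(\bar p).$$
These are exactly the factors in (3.4) and (4.2). ∎

### 4.2. Algebraicity

By Proposition 4.1, (M) says
$$\operatorname{res}_{\mathsf h}\ a^{-j}\mathcal A^\chi\mathcal B^{K^2}\mathcal C_\xi\,\frac{da}a=\frac{\delta_{j0}}r\,Z_r(f)\qquad(j\geq 0). \tag{4.3}$$
Fix $j$ and a monomial in $f$. By homogeneity only one $c_2$ contributes. It is independent of $\xi$ and decreases as $j$ grows. The corresponding coefficient of (4.3) is valid once the slope condition holds and $\chi(L,E)>j$.

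**Proposition 4.2.** *The series $\mathcal A$ and $\mathcal B$ lie in $\mathbb K[[t]]$. They are regular and invertible at $\mathsf c$.*

*Proof.* Let $S$ be an elliptic K3 surface, an elliptic surface with $\chi=3$, or an elliptic K3 surface blown up at a point, in each case with a section. Take $c_1\mathsf F=1$, $s=0$ and $\xi=-n\mathsf F$. In the third case let $c_1$ be a pullback. Then (4.2) is $g^n$. Put $\omega=\mathcal A^\chi\mathcal B^{K^2}\mathcal C_0\,da/a$.

Differentiating in the $x^2$-coefficient of $f^{(4)}$ multiplies $\omega$ by $-P$, where $P=\operatorname{Res}x^2\,d\log Y$. Work over an Artinian quotient $\mathsf A$ of $\Bbbk[[f]]$, and let $\varphi=P^ka^{-j}$. By (4.3), $\operatorname{res}_{\mathsf h}g^n\varphi\,\omega$ is independent of $n$ for $n\gg0$, and it is zero if $j>0$.

Hence the trace of $\varphi\omega$ along $g$, an element of $\mathsf A((1/g))\,dg$, is a Laurent polynomial plus a multiple of $dg/(g-1)$. That multiple is zero if $j>0$. Traces and residues have their usual properties here, because an infinitesimal automorphism of $\mathbb K\otimes\mathsf A$ carries $g$ to its reduction.

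The powers of $1/a$ span $\mathbb K$ over $\Bbbk(g)$, and the trace form is nondegenerate. So $\omega$ is a rational differential.

Since $\mathsf c$ is the only point over $g=1$, we also get $\operatorname{res}_{\mathsf c}P^ka^{-j}\omega=0$ for all $k\ge0$ and $j>0$. For constant $t$, the value $P(\mathsf c)=-2r\lambda_*$ generates the residue field. So these functions span a dense subspace of the ideal $(1/a)$ in the completed local ring. Thus $\omega$ has at most a simple pole at $\mathsf c$. In other words, $\mathcal A^\chi\mathcal B^{K^2}\mathcal C_0$ is rational and regular at $\mathsf c$.

In each of the three cases $\mathcal C_0$ is a unit at $\mathsf c$. This is clear for K3. For $\chi=3$, the sum over $\beta$ is $\prod(1-\bar p_j/p_j)$. For the blow-up, it is the sum of $1/\mathfrak b$ over all choices of the $p_j$. For constant $t$, Vandermonde's formula evaluates this sum as
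$$\det\Big(\frac{p_j^k-\bar p_j^k}{p_j-\bar p_j}\Big)_{j,k=1}^{r-1}\Big/\prod_{j<k}\big(x(p_k)-x(p_j)\big)=1,$$
since the $(j,k)$ entry is a monic polynomial in $x(p_j)$ of degree $k-1$.

So $\mathcal A^2$, $\mathcal A^3$ and $\mathcal A^2\mathcal B^{-1}$ are rational and regular at $\mathsf c$. If one of them vanished at $\mathsf c$ for constant $t$, the trace of $\omega$ would have no pole at $g=1$. Then $Z_r$ would vanish for constant $t$ and no insertions. This contradicts (E) and (B), applied with $c_1$ chosen so that $\mathrm{vd}=0$ occurs. ∎

### 4.3. Proof of Theorem 3.1

Let $S$ be arbitrary and take $\xi=-nH$. Fix a monomial in $f$. Its coefficient in $\mathcal A^\chi\mathcal B^{K^2}\mathcal C_\xi$ is a rational function whose poles lie in a finite set independent of $n$.

In (4.2), only the exponents of $g$ and of the unipotent factor $e^{-t_+(\nu)}$ grow faster than linearly in $n$. So the poles outside $\mathsf h$ have order $O(n)$. At the zeros of $a$, the coefficient vanishes to an order that grows quadratically in $n$.

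Choose a polynomial $\Pi$ of degree $O(n)$, with $\Pi(0)=1$, such that $\Pi(1/a)$ cancels all poles at which $a\ne0,\infty$. For $n\gg0$, the chosen coefficient of
$$\Pi(1/a)\,\mathcal A^\chi\mathcal B^{K^2}\mathcal C_\xi\,\frac{da}a$$
has poles only at $\mathsf h$ and $\mathsf c$.

Since $\chi(L,E)$ grows quadratically, (4.3) applies to every term of $\Pi$. So the residue at $\mathsf h$ is $Z_r/r$. The residue at $\mathsf c$ is $-\sum_{\lambda_*}\mathcal A(\mathsf c)^\chi\mathcal B(\mathsf c)^{K^2}\mathcal C$. The residue theorem proves Theorem 3.1, with $A_0=\mathcal A(\mathsf c)$ and $B_0=\mathcal B(\mathsf c)$. ∎

## 5. Proof of Theorem A

### 5.1. Spectral curves

Let $\mathfrak q$ be small and let $\mathcal P(x)=\prod_l[x-\alpha_l]$, with generic $\alpha_l$. Put
$$\mathfrak F(x,W)=\sum_{k\in\mathbb Z}(-1)^k\mathfrak q^{k^2/2}W^k\,\mathcal P(x-km). \tag{5.1}$$
Then $\mathfrak F(x-m,\mathfrak qW)=-\mathfrak q^{-1/2}W^{-1}\mathfrak F(x,W)$. For $x$ outside small discs around the $\alpha_l$, factor $\mathfrak F$ over its roots $W'$:
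$$\mathfrak F=\mathcal Y(x)\prod_{k\ge1}(1-\mathfrak q^k)\prod_{|W'|>1}(1-W/W')\prod_{|W'|<1}(1-W'/W).$$
Let $W_+$ be the smallest large root and $W_-$ the largest small root. Quasi-periodicity gives
$$W_+=\mathfrak q^{-1/2}\frac{\mathcal Y(x)}{\mathcal Y(x-m)},\qquad W_-(x)=\mathfrak q\,W_+(x+m).$$

Over each disc, the roots $W_\pm$ form a double cover with two branch points $c\pm2i\sqrt\lambda$, so $w$ is a coordinate on the cover. Exchanging $W_+$ and $W_-$ sends $\mathcal Y$ to $\bar{\mathcal Y}=\mathcal YW_-/W_+$. Hence
$$\mathcal Y\bar{\mathcal Y}=\mathfrak q\,\mathcal Y(x-m)\,\mathcal Y(x+m). \tag{5.2}$$

Put $\operatorname{Tr}_l\varphi=\frac1{2\pi i}\oint_{\alpha_l}\varphi\,d\log\mathcal Y$. By Jacobi's triple product, $\mathcal Y/\mathcal P\to1$ at both ends of the cylinder $\mathbb C/2\pi i\mathbb Z$. Cauchy's formula then gives $\mathcal Y=\exp\sum_l\operatorname{Tr}_l\log[x-\cdot\,]$.

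On the $l$-th disc, $Y_l=\exp\operatorname{Tr}_l\log(x-\cdot)$ differs from $\mathcal Y$ by a unit. Define $t$ there by $Y_l\bar Y_l=-e^t$. The Laurent expansion of $\log(Y_l/w)$ shows that $Y_l=we^{t_+(\bar w)}$ and $\lambda=e^{t_0}$. So $Y_l$ is, up to translation, the rank one function of (3.2).

### 5.2. The critical point

By virtual Riemann–Roch, $\widehat\chi(M)$ is the integral of the multiplicative class of $T^{\rm vir}=\chi(\mathcal O,\mathcal O)-\chi(\mathbb E,\mathbb E)$ attached to $e^{k(x)}=x[x-m]/[x]$. This is an insertion as in Lemma 2.2, with $U$ quadratic. It is unchanged by twisting $\mathbb E$.

The constant $k(0)$ replaces $\Lambda=q^{1/2r}$ by $[-m]\Lambda$. The rest of the graph sum converges $\Lambda$-adically, by homogeneity. Theorem 3.1 and Lemmas 3.2 and 2.2 now show that $\widehat\chi(M)$ is the coefficient of $q^{c_2-\frac{r-1}{2r}c_1^2}$ in
$$r^2A^\chi B^{K^2}\sum_\beta\prod_j\zeta^{jc_1\beta_j}SW(\beta_j)\prod_{j\le k}D_{jk}^{\beta_j\beta_k}, \tag{5.3}$$
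for universal Laurent series $A,B,D_{jk}$ in $\Lambda$. The second factor $r$ comes from the sum over $\lambda_*$. Put $B_I=B\prod_{j\le k\text{ in }I}D_{jk}$.

**Proposition 5.1.** *We have $B_I^{-1}\propto d_I^h$, for the solution of (2.1) with $u_j\to\frac14-\frac j{2r}$ as $q\to0$.*

*Proof.* Put $K=\kappa$ and $\beta_j=\kappa\mathbf 1_I(j)$. Up to a term independent of $I$, $\log B_I$ is the coefficient of $\kappa^2$ in the critical value of Lemma 2.2. By (3.5), this choice of $\beta$ amounts to flipping the nodes in $I$. Write $p_j^I$ and $J_I$ for the flipped data.

Put $\mathcal Y=\exp\operatorname{Tr}\log[x-\cdot\,]$. To first order in $\kappa$, the critical point equation is
$$e^t=(-1)^rq\,(Y/\mathcal Y)^2\,\mathcal Y(x-m-\kappa/2)\,\mathcal Y(x+m+\kappa/2). \tag{5.4}$$
The right side depends on $t$ through the moments $\operatorname{Tr}x^k=O(\Lambda^k)$, $k\ge2$. For small $\Lambda$, this equation and its linearization are therefore fixed point equations for contractions on holomorphic functions on a fixed disc. So we may work with their unique analytic solutions.

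At $\kappa=0$, (5.4) says $\mathcal Y\bar{\mathcal Y}=q\,\mathcal Y(x-m)\mathcal Y(x+m)$. The solution is the $r$-th power of the function of §5.1 for $\mathcal P=[x]$ and $\mathfrak q=q^{1/r}$. With $W=e^{2\pi iu}$, the spectral curve is $e^x=X^h(u)$, and $R=(W_+/W_-)^r$. So $p_j$ and $\bar p_j$ correspond to $u_j$ and $\bar u_j=u_j+j/r$.

Let $s^I$ be the first-order displacement of $\partial f$ at the critical point. By (3.4) and (3.6), the first-order term of $\log Y\,dx$ is $d(s_+^I(\bar w)-J_I(\bar w))$.

Let $j\notin I$ and $I'=I\cup\{j\}$. The quadratic functions whose critical values we compare have the same quadratic part. Their linear parts differ by $s_+(\bar p_j)-s_+(p_j)$. Hence
$$B_{I'}/B_I=\mathfrak v_j^I\,\exp\big(s_+(\bar p_j)-s_+(p_j)\big),\qquad s=\tfrac12(s^I+s^{I'}).$$
Inserting the definitions of $\mathfrak v_j$ and $J$ gives
$$(B_{I'}/B_I)^4=(T_IT_{I'})(p_j),\qquad T_I=\exp2\big(s_+^I(\bar w)-s_+^I(w)-J_I(\bar w)+J_I(w)\big). \tag{5.5}$$
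Note that $T_I=-1$ where $w=\bar w$.

To compute $T_I$, let $\varpi$ be the first-order term of $\log\mathcal Y\,dx$. Then $d\log T_I=2(\varpi-\bar\varpi)$. The differential $\varpi$ is regular at both ends of the cylinder. It has residue $-1$ at each $\bar p_k^I$ and residue $-\frac12$ where $w=\bar w$. By (3.8) and (5.4),
$$\varpi+\bar\varpi-\varpi(x+m)-\varpi(x-m)=\tfrac12\,d\log\frac{\mathcal Y(x+m)}{\mathcal Y(x-m)}-d\log(R^{1/2}-R^{-1/2}). \tag{5.6}$$

Put $\Xi(x)=\prod_{|W'|<1<|W''|}(1-(W'/W'')^r)$, a product over pairs of roots of $\mathfrak F(x,\cdot)$. Cancelling common factors gives
$$\frac{\Xi\,\bar\Xi}{\Xi(x+m)\,\Xi(x-m)}=(1-R)(1-R^{-1}).$$
So $\varpi_1=\varpi+\frac12d\log\Xi$ satisfies (5.6) without its last term. Its only poles are at $p_k^I$ and $\bar p_k^I$, with residues $\frac12$ and $-\frac12$.

Regard
$$\omega=\varpi_1(x)-\varpi_1(x-m)+\tfrac12\,d\log\mathcal Y(x-m)$$
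as a differential in $W=W_+(x)$. It is meromorphic near $1\le|W|\le|\mathfrak q|^{-1}$. The equation for $\varpi_1$ says that $\omega(\mathfrak qW)=\omega(W)+\frac r2\,d\log W$. Besides the poles at the nodes, $\omega$ has residue $-r/4$ at each end of the cylinder. Its period around the disc is zero. These properties determine it:
$$2\omega=d\log\Psi_I,\qquad\Psi_I(u)=\big(\vartheta_4(u+\tfrac z2)\,\vartheta_4(u-\tfrac z2)\big)^{-r/2}\prod_k\frac{\vartheta_1(u-u_k^I)}{\vartheta_1(u-\bar u_k^I)}.$$
Here the modulus is $\tau/r$, and $\bar u_k^I$ is the other point of the node containing $u_k^I$.

Comparing values at $w=\bar w$ gives $T_I=(\bar\Xi/\Xi)\,\Psi_I(W_+)/\Psi_I(W_-)$. Also $\bar\Xi/\Xi=-1$ wherever $R=1$. Put $\varrho=\vartheta_4(\bar u_j+z/2)/\vartheta_4(u_j+z/2)$. By (5.5) and (2.1),
$$(B_{I'}/B_I)^2=\pm\varrho^r\prod_{k\ne j}\frac{\vartheta_1(u_j-u_k^I)\,\vartheta_1(\bar u_j-\bar u_k^I)}{\vartheta_1(u_j-\bar u_k^I)\,\vartheta_1(\bar u_j-u_k^I)}. \tag{5.7}$$

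The elliptic function $\prod_{l=1}^{r-1}(1-X^h(u+l/r)/X^h(u))$ has opposite derivatives at its zeros $u_j$ and $\bar u_j$. By its divisor, it equals a constant times an integral power of $e^{2\pi iu}$ times
$$\frac{\vartheta_4(u-z/2)\prod_k\vartheta_1(u-u_k)\,\vartheta_1(u-\bar u_k)}{\vartheta_4(u+z/2)^{r-1}\prod_{l=0}^{r-1}\vartheta_4(u+l/r-z/2)}.$$
It follows that
$$\varrho^{r-2}\prod_{k\ne j}\frac{\vartheta_1(u_j-u_k)\,\vartheta_1(u_j-\bar u_k)}{\vartheta_1(\bar u_j-u_k)\,\vartheta_1(\bar u_j-\bar u_k)}$$
is a root of unity. Multiplying (5.7) by it shows that $B_{I'}/B_I$ and $d_I^h/d_{I'}^h$ agree up to a constant. At $\Lambda=0$ both equal
$$-\frac{p_j}{\bar p_j}\prod_{k\ne j}\frac{p_k^I-p_j}{p_k^I-\bar p_j},$$
so the constant is $1$. ∎

### 5.3. Normalization

Let $S$ be an elliptic K3 surface with section $\Gamma$, or its blow-up. Take $c_1=\Gamma+k\mathsf F$, adding $\ell\mathsf E$ on the blow-up.

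The series (5.3) does not depend on $k$. Its $\Lambda$-exponents have the parity of $(r-1)c_1^2$, because $q^{c_1K/2}\mathcal C$ depends only on $\lambda_*$. As $k$ and $c_2$ vary, $2rc_2-(r-1)c_1^2$ takes every value of this parity. So (E) and (B) determine the whole series:
$$rA=\pm\frac{q^{r/2}[m]}{\psi(\tau/r,z)},\qquad\sum_I\zeta^{-\ell N(I)}B_I^{-1}=\frac{q^{r/24}\,\Theta_\ell}{\eta^r}. \tag{5.8}$$
On an elliptic surface with $\chi=3$ and $c_1\mathsf F=1$, the series (5.3) is $r^2A^3\prod_j(1-\zeta^j)=(rA)^3$. By (E), the sign in (5.8) is $+$.

Averaging (5.8) over $\ell$ and using Proposition 5.1 gives
$$B_I^{-1}=e_I\Big(-\frac1\tau,\frac z\tau\Big)\,\frac{q^{r/24}\,\Theta^\vee}{r\,\eta^r}.$$
Substituting in (5.3) proves Theorem A. ∎

Poisson summation gives
$$\Theta_\ell\Big(-\frac1\tau,\frac z\tau\Big)=r^{-1/2}\Big(\frac\tau i\Big)^{(r-1)/2}e^{\pi i(\rho,\rho)z^2/\tau}\sum_k\zeta^{k\ell}\,\Theta_k(\tau,z). \tag{5.9}$$
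By Lemma 2.1 and analytic continuation, (5.8) therefore yields, for every admissible tuple,
$$\sum_{N(I)\equiv\ell}e_I=\Theta_\ell/\Theta_0. \tag{5.10}$$

## 6. Proof of Theorem B

We use the following results of [La] and [AKL, Theorem 1.1, Proposition 1.3, Theorem 1.6]. The vertical contribution has the form asserted in Theorem B, with certain universal series $\tilde C_0,\tilde C_{jk}$ in place of $C_0,C_{jk}$. They have three properties.

1. The corresponding $\tilde e_I$ satisfy (5.10).
2. The series $q^{j(r-j)/2r}\tilde C_{jj}$ is an invertible power series in $q$.
3. Let $F_0(a_0,\dots,a_{r-1})$ be the limit at $\epsilon=0$ of $\epsilon_1\epsilon_2\log\sum_nq^n\widehat\chi(M_{\mathbb P^2}(r,n))$. Here $M_{\mathbb P^2}(r,n)$ is the framed moduli space, with framing weights $e^{a_l}$. Put $a_l=-lm+b_1+\dots+b_l$. Then for $j<k$,
$$\tilde C_{jk}=\tilde C_{r-k,r-j}=q^{-\frac{j(r-k)}r}\,\frac{[km]\,[(r-j)m]}{[(k-j)m]\,[rm]}\,\exp\big(\partial_{b_j}\partial_{b_k}F_0\big)\Big|_{b=0}.$$

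We use the distinguished tuple. By (1.3), $C_{jk}$ and $\tilde C_{jk}$ have the same leading term for $j<k$.

**Proposition 6.1.** *For $j<k$ we have $\tilde C_{jk}=C_{jk}$.*

*Proof.* **The derivative of $F_0$.** For generic $a$, localization for the framing torus gives an integral over $r$ Hilbert schemes of $\mathbb C^2$, with a quadratic insertion. Apply Lemma 2.2 and §3.2. The critical point equations are (5.2), with $\mathfrak q=q$, on each of $r$ discs, together with $\operatorname{Tr}_lx=a_l$. They are solved by §5.1.

Let $x_l(W)$ be the root of $\mathfrak F(\cdot,W)$ near $\alpha_l$. Up to a constant, $\log\mathcal Y$ is the mean of $\log\mathfrak F$ over $|W|=1$. So $\operatorname{Tr}_l\varphi$ is the mean of $\varphi(x_l(W))$, and
$$a_l=\oint x_l\,\frac{dW}{2\pi iW},\qquad q\partial_qF_0=-\frac12\sum_l\oint(x_l-a_l)^2\,\frac{dW}{2\pi iW}. \tag{6.1}$$
The map $\alpha\mapsto a$ is the identity at $q=0$. The $q$-coefficients of both sides of (6.1) are holomorphic wherever the $e^{a_l}$ are distinct. So (6.1) also holds near $b=0$.

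**The curve at $b=0$.** Put $W=-q^{1/2}e^{2\pi iv}$ and consider the curve
$$\prod_{l=0}^{r-1}\big(e^x-y^lX(v+l\tau)\big)=0.$$
After clearing denominators, the coefficient of each power of $e^x$ is a theta function of order one for $\mathbb Z+\mathbb Z\tau$, with the quasi-periodicity prescribed by (5.1). So this curve has the form $\mathfrak F=0$.

Let $x_0(v)=\log X(v)$, and let $\int_l$ be the integral over one period along the line $\operatorname{Im}v=(l+\frac12)\operatorname{Im}\tau$. On this curve and on nearby ones, the roots are $lm+x(v+l\tau)$, where $x(v)$ deforms $x_0(v)$. Hence
$$a_{r-1-l}=(l+1)m+\int_lx\,dv\qquad(0\le l<r).$$
The integrals $\int_lx_0\,dv$ are all equal, so this curve has $b=0$, up to translation of $x$. Put $\mathsf b_j=b_{r-j}=\int_{j-1}x\,dv-\int_jx\,dv$. By the symmetry in property 3, we may use $\mathsf b$ in place of $b$.

**The deformation.** Two roots coincide only at the nodes $\{v_j,\bar v_j\}$, where now $\bar v_j=v_j+j\tau$. They cross transversally there. The zeros and poles of $e^x$ do not move. So the Taylor coefficients of $x-x_0$ in $\mathsf b$ are elliptic functions for $\mathbb Z+\mathbb Zr\tau$, with poles only at the nodes.

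Near the $j$-th node, the discriminant of the two roots is a unit times $(v-v_j-\delta_j)^2+\varepsilon_j$. Taking the period around the node shows that $\varepsilon_j$ is a unit times $\mathsf b_j$.

Set all $\mathsf b_l$ other than $\mathsf b_j,\mathsf b_k$ to zero, keep $\int_0x\,dv$ fixed, and work modulo $\mathsf b_j^2$ and $\mathsf b_k^2$. Then $x-x_0$ has only simple poles, at the displaced nodes. Write $\{\varphi\}_j=\varphi(\bar v_j)-\varphi(v_j)$, use a prime for $d/dv$, and put
$$\phi_j=\frac1{2\pi i}\log\frac{\vartheta_1(v-\bar v_j\,|\,r\tau)}{\vartheta_1(v-v_j\,|\,r\tau)}+n_jv,$$
where the integer $n_j$ is chosen so that $\int_0\phi_j'\,dv=0$. We obtain
$$x=x_0+\mathsf b_j\,\phi_j'(v-\delta_j)+\mathsf b_k\,\phi_k'(v-\delta_k).$$
The node condition $\{x\}_j=-jm$ gives $\delta_j=-\mathsf b_k\{\phi_k'\}_j/\{x_0'\}_j$ modulo $\mathsf b_j$, and similarly for $\delta_k$.

The periods $\int_l\phi_j'\,dv$ are integers. So (6.1) and integration by parts give, up to a term independent of $\tau$,
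$$-q\partial_q\partial_{\mathsf b_j}\partial_{\mathsf b_k}F_0=\sum_{l=0}^{r-1}\int_l\Big(\phi_j'\phi_k'-\frac{\{\phi_k'\}_j}{\{x_0'\}_j}\,x_0'\phi_j'-\frac{\{\phi_j'\}_k}{\{x_0'\}_k}\,x_0'\phi_k'\Big)dv. \tag{6.2}$$

**Evaluation.** Let $\varphi$ be $x_0$ or $\phi_j$. Apply the residue theorem to $(\partial_\tau\varphi+l\varphi')\,\phi_k'\,dv$ on the strip between lines $l-1$ and $l$, and sum over $0\leq l<r$.

The boundary terms add up to $\sum_l\int_l\varphi'\phi_k'\,dv$ plus a constant. This constant is a multiple of the $\tau$-derivative of the quasi-period $\varphi(v+r\tau)-\varphi(v)$, so it vanishes for $\varphi=x_0$. Write a dot for $d/d\tau$. Since $\{x_0\}_k=-km$ is constant, the residues give
$$\sum_l\int_lx_0'\phi_k'\,dv=-\dot v_k\{x_0'\}_k,$$
$$\sum_l\int_l\phi_j'\phi_k'\,dv=\frac d{d\tau}\{\phi_j\}_k-\dot v_k\{\phi_j'\}_k-\dot v_j\{\phi_k'\}_j+\text{const}.$$

So the right side of (6.2) is $\frac d{d\tau}\{\phi_j\}_k$ plus a constant. By (1.2), $2\pi i\{\phi_j\}_k+\log C_{jk}$ is affine in $\tau$. Hence $\tilde C_{jk}/C_{jk}$ is a constant times a power of $q$. The leading terms agree, so the ratio is $1$. ∎

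It remains to find the diagonal series. For $0<\ell<r$, divide the $\ell$-th equation (5.10) by the equation for $\ell=0$. The term $e_I/e_\emptyset$ has $q$-order $\frac12\big|\sum_{j\in I}\omega_j\big|^2$. The unique shortest dominant weight in the class $\ell$ is $\omega_\ell$.

So in the unknowns $\mathsf x_j=q^{-j(r-j)/2r}C_{jj}^{-1}$, the equations have the form
$$\mathsf x_\ell=\text{const}+q\cdot\big(\text{a polynomial in }\mathsf x\text{ over }\mathbb C[[q]]\big).$$
The coefficients depend only on the $\Theta_\ell$ and the off-diagonal series. Such a system has exactly one solution in power series. Both $C$ and $\tilde C$ solve it, so $C_{jj}=\tilde C_{jj}$. The equation for $\ell=0$ then gives $C_0=\tilde C_0$. This proves Theorem B. ∎

## 7. Proof of Theorem C

For $r=2$ we have $C_0=1$ and $C_{11}=\Theta_0/\Theta_1$. The transformation law of the resulting formula is verified in [VW, GK2]. Let $r$ be an odd prime.

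**Lemma 7.1.** *Let $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(r)$, $\mathsf j=c\tau+d$ and $\tau^*=(a\tau+b)/\mathsf j$. Then*
$$\Phi_\mu(\tau^*,z/\mathsf j)=\zeta^{-ab(r-1)\mu^2/2}\,\Phi_{a\mu}(\tau,z).$$

*Proof.* Since $r$ is odd, we may shift each $v_j$ by $\pm\frac12$ while keeping $v_{r-j}=-v_j$. This replaces $\vartheta_2$ by $\vartheta_1$ in (1.1) and (1.2). By quasi-periodicity, (1.2) is unchanged if one $v_j^I$ is increased by $r\tau$ and $N$ is increased by $r$.

Use the transformation law
$$\vartheta_1(v/\mathsf j\,|\,r\tau^*)=\text{const}\cdot e^{\pi icv^2/r\mathsf j}\,\vartheta_1(v\,|\,r\tau)$$
and the identity $c\tau^*+1/\mathsf j=a$. They show that $v_j^*=v_{aj}/\mathsf j$, with indices modulo $r$, is admissible at $(\tau^*,z/\mathsf j)$.

For $j\in I$ we have $\mathsf j\,v_j^{*I}=v_{aj}+aj\tau+bj$. The integers $bj$ contribute the sign $(-1)^{bN}$. By (2.2), the Gaussian factors combine with the powers of $q^*$ and $y^*$ in (1.2) to give
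$$q^{-(aN)^2/2r}\,y^{(r-1)aN/2}\,e^{-\pi iabN^2/r}.$$
Since $1+a+b\equiv ab\pmod 2$, we get
$$d_I^*\propto(-1)^{(1+a+b)N}e^{-\pi iabN^2/r}\,d_{aI}=\zeta^{ab(r-1)N^2/2}\,d_{aI}.$$
Hence $e_I^*=\zeta^{ab(r-1)N^2/2}e_{aI}$. Relabelling the $\beta_j$ and using Lemma 2.1 proves the lemma. ∎

Put $e=12\chi-K^2$ and $k=-5\chi+(K^2+re)/2\in\mathbb Z$. For any of our series $Z$, write $\widehat Z=\eta^{re}Z$.

The form $-\frac{r-1}{2r}\mu^2$ on $H^2(S,\mathbb Z/r)$ is the discriminant form of $A_{r-1}\otimes H^2(S,\mathbb Z)(-1)$. Its signature is $-(r-1)K^2$ modulo $8$. Its Weil representation [St] defines a right action of $SL_2(\mathbb Z)$, of weight $k$ and index $-\mathsf m/2$, on vectors $F=(F_\mu(\tau,z))$. With $\mathsf S,\mathsf T$ the standard generators:

- $(F|\mathsf T)_\mu=\zeta^{(r-1)\mu^2/2}F_\mu(\tau+1,z)$.
- $F|\mathsf S=F'$ means
$$F_\mu(-1/\tau,z/\tau)=i^{(r-1)K^2/2}\,\tau^ke^{-\pi i\mathsf mz^2/\tau}\,r^{-b_2/2}\sum_{\mu'}\zeta^{-\mu\mu'}F'_{\mu'}(\tau,z).$$
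- Invariance under $\Gamma_0(r)$ means
$$F_\mu(\tau^*,z/\mathsf j)=\Big(\frac dr\Big)^{b_2}\mathsf j^{\,k}e^{-\pi i\mathsf mcz^2/\mathsf j}\,\zeta^{-ab(r-1)\mu^2/2}F_{a\mu}(\tau,z).$$

We have
$$\widehat Z_\mu^{\rm ver}=\Big(\frac{\eta^{12r}}{\psi(r\tau,rz)}\Big)^\chi\,\Theta_0^{-K^2}\,\Phi_\mu .$$
The function $\psi$ is a Jacobi form of weight $5$ and index $\frac12$. Both $\psi$ and $\eta^{12}$ have the sign character of $SL_2(\mathbb Z/2)$. Since $r$ is odd, the first factor therefore has trivial character on $\Gamma_0(r)$.

The function $\Theta_0$ has weight $\frac{r-1}2$, index $\frac12(\rho,\rho)=\frac{r(r^2-1)}{24}$ and character $\left(\frac dr\right)$. Also $b_2\equiv K^2\pmod2$. So Lemma 7.1 shows that $\widehat Z^{\rm ver}$ is $\Gamma_0(r)$-invariant.

Next, (5.9) and $\psi(-1/\tau,z/\tau)=-\tau^5e^{\pi iz^2/\tau}\psi(\tau,z)$ give $\widehat Z^{\rm ver}|\mathsf S=\widehat Z^{\rm hor}/r$. Averaging over powers of $\mathsf T$ is the projection $\mathrm{pr}_\mu$. Therefore
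$$r\widehat Z=\widehat Z^{\rm ver}+\sum_{l=0}^{r-1}\widehat Z^{\rm ver}|\mathsf S\mathsf T^l.$$
Since $r$ is prime, the elements $1$ and $\mathsf S\mathsf T^l$ represent the cosets $\Gamma_0(r)\backslash SL_2(\mathbb Z)$. So $\widehat Z$ is invariant under $SL_2(\mathbb Z)$. Dividing $\widehat Z|\mathsf S=\widehat Z$ by $\eta^{re}$ gives Theorem C. ∎

## References

- [AKL] N. Arbesfeld, M. Kool, T. Laarakker, *Vafa–Witten invariants from wall-crossing for framed sheaves*, arXiv:2602.07898.
- [Br] T. Bridgeland, *Fourier–Mukai transforms for elliptic surfaces*, J. reine angew. Math. 498 (1998).
- [DW] R. Donagi, E. Witten, *Supersymmetric Yang–Mills theory and integrable systems*, Nucl. Phys. B 460 (1996).
- [EGL] G. Ellingsrud, L. Göttsche, M. Lehn, *On the cobordism class of the Hilbert scheme of a surface*, J. Algebraic Geom. 10 (2001).
- [GK1] L. Göttsche, M. Kool, *Virtual refinements of the Vafa–Witten formula*, arXiv:1703.07196.
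- [GK2] L. Göttsche, M. Kool, *Refined SU(3) Vafa–Witten invariants and modularity*, arXiv:1808.03245.
- [GKL] L. Göttsche, M. Kool, T. Laarakker, *SU(r) Vafa–Witten invariants, Ramanujan's continued fractions, and cosmic strings*, arXiv:2108.13413.
- [GKMT] N. Garner, M. Kool, J. Manschot, Y. Tanaka, *Quantum field theory and four-manifolds: perspectives from physics and geometry*, arXiv:2610.30288.
- [GNY] L. Göttsche, H. Nakajima, K. Yoshioka, *Donaldson = Seiberg–Witten from Mochizuki's formula and instanton counting*, Publ. RIMS 47 (2011).
- [GS] L. Göttsche, W. Soergel, *Perverse sheaves and the cohomology of Hilbert schemes of smooth algebraic surfaces*, Math. Ann. 296 (1993).
- [JK] Y. Jiang, M. Kool, *Twisted sheaves and $SU(r)/\mathbb Z_r$ Vafa–Witten theory*, Math. Ann. 382 (2022).
- [JLZ] Q. Jiang, W.-P. Li, Y. Zhao, *Instantons on the blown-up surface and the affine vertex algebra*, arXiv:2511.18959.
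- [Jo] D. Joyce, *The structure of invariants counting coherent sheaves on complex surfaces*, lecture, January 2023.
- [KLT] N. Kuhn, O. Leigh, Y. Tanaka, *The blowup formula for the instanton part of Vafa–Witten invariants on projective surfaces*, arXiv:2205.12953.
- [La] T. Laarakker, *Monopole contributions to refined Vafa–Witten invariants*, Geom. Topol. 24 (2020).
- [MN] A. Marshakov, N. Nekrasov, *Extended Seiberg–Witten theory and integrable hierarchy*, JHEP (2007).
- [Mo] T. Mochizuki, *Donaldson type invariants for algebraic surfaces*, Lecture Notes in Math. 1972 (2009); see also arXiv:math/0210211, §1.2.
- [Ne] N. Nekrasov, *BPS/CFT correspondence: non-perturbative Dyson–Schwinger equations and qq-characters*, JHEP (2016).
- [NO] N. Nekrasov, A. Okounkov, *Seiberg–Witten theory and random partitions*, in The Unity of Mathematics (2006).
- [NP] N. Nekrasov, V. Pestun, *Seiberg–Witten geometry of four-dimensional N=2 quiver gauge theories*, arXiv:1211.2240.
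- [NY] H. Nakajima, K. Yoshioka, *Lectures on instanton counting*, arXiv:math/0311058.
- [OP] D. Oprea, R. Pandharipande, *Quot schemes of curves and surfaces: virtual classes, integrals, Euler characteristics*, Geom. Topol. 25 (2021).
- [St] F. Strömberg, *Weil representations associated with finite quadratic modules*, Math. Z. 275 (2013).
- [Th] R. Thomas, *Equivariant K-theory and refined Vafa–Witten invariants*, Comm. Math. Phys. 378 (2020).
- [TT] Y. Tanaka, R. Thomas, *Vafa–Witten invariants for projective surfaces I: stable case*, J. Algebraic Geom. 29 (2020).
- [VW] C. Vafa, E. Witten, *A strong coupling test of S-duality*, Nucl. Phys. B 431 (1994).
- [Yo] K. Yoshioka, *Moduli spaces of stable sheaves on abelian surfaces*, Math. Ann. 321 (2001).
- [Z] Y. Zhao, *Hilbert schemes on blowing ups and the free Boson*, arXiv preprint, August 2024.
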